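\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimB}{\dim_{\mathrm B}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Projections of Diagonal Invariant Sets and Measures]
{Dimension and Critical Hausdorff Measure for Projections of Diagonal
Invariant Sets and Measures}
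\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A80; Secondary 28A78, 37C45, 37B10}
\keywords{Invariant measure, projection, Bedford--McMullen subshift,
critical Hausdorff measure}

\begin{abstract}
Let $\Lambda=\diag(m_1,\ldots,m_d)$, where the integers $m_i\ge2$ are pairwise
multiplicatively independent, and let $\pi$ be a linear functional with no zero
coefficient. We prove that every $\Lambda$-invariant probability measure
$\lambda$ on the torus satisfies
\[
  \dim\pi\lambda=\min\{1,\dim\lambda\}.
\]
The same holds for compact invariant sets, and for $C^1$ functions with
nonvanishing partial derivatives. The case $d=2$ is a conjecture of Ferguson,
Fraser and Sahlsten. For a planar invariant set $K$ with weak specification and
$\gamma=\dimH K<1$, we also prove that, for every such $\pi$,
\[
  \dimH K<\dimB K\quad\Longleftrightarrow\quad\HH^\gamma(\pi K)=\infty,
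\]
and that $\HH^\gamma$ is then not $\sigma$-finite on $\pi K$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$, let $m_1>\cdots>m_d\ge2$ be integers, and put
\[
  \Lambda=\diag(m_1,\ldots,m_d),\qquad
  \cA=\prod_{i=1}^d\{0,\ldots,m_i-1\},\qquad
  R(x)=\sum_{j\ge1}\Lambda^{-j}x_j\quad(x\in\cA^{\NN}).
\]
Our standing assumption is that
\begin{equation}\label{eq:independent}
  \log m_i/\log m_j\notin\mathbb Q\qquad\text{whenever }i\ne j.
\end{equation}
A \emph{subshift} is a nonempty closed set $X\subset\cA^{\NN}$ which the left
shift maps into itself. The finite words appearing in $X$ are called
\emph{admissible}, and $\cL_N(X)$ is the set of those of length $N$. We say that
$X$ has \emph{weak specification} if there is $p\ge0$ such that, for any
admissible $I$ and $J$, the word $IWJ$ is admissible for some $W$ of length at
most $p$.

We identify the torus with $[0,1)^d$. Every probability measure invariant under
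$z\mapsto\Lambda z\bmod1$ is then the image $R\mu$ of a shift-invariant measure
$\mu$, and every compact invariant set is coded by a subshift. The dimension of
a measure is
\[
  \dim\lambda=\inf\{\dimH E:E\text{ Borel},\ \lambda(E)>0\}.
\]
A vector $w\in\RR^d$ is \emph{non-principal} if none of its entries is zero.
We write $\pi_w(z)=w\cdot z$.
\smallskip

By the Marstrand--Mattila theorem, $\dimH\pi_wK=\min\{1,\dimH K\}$ for almost
every $w$. For sets of arithmetic origin one expects no exceptions other than
the evident ones. Furstenberg conjectured this for the product of a
$\times m_1$-invariant set and a $\times m_2$-invariant set. Peres and Shmerkin
\cite{PS} treated products of self-similar sets. Hochman and Shmerkin \cite{HS}
proved the full conjecture, together with its analogue for products of
invariant measures.

Most $\Lambda$-invariant sets and measures are not products. Ferguson, Jordan
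and Shmerkin \cite{FJS} proved the projection theorem for Bedford--McMullen
carpets. Ferguson, Fraser and Sahlsten \cite{FFS} proved it for Bernoulli
measures on these carpets, and proposed the general statement.

\begin{conjecture}[\cite{FFS}]
Let $d=2$ and assume \eqref{eq:independent}. Then
$\dim\pi_w\lambda=\min\{1,\dim\lambda\}$ for every $\Lambda$-invariant
probability measure $\lambda$ and every non-principal $w$.
\end{conjecture}

Our first result proves the conjecture, in all dimensions and for smooth images.

\begin{theorem}\label{thm:dimension}
Assume \eqref{eq:independent}. Let $O\subset\RR^d$ be open, and let
$f:O\to\RR$ be a $C^1$ function whose gradient is everywhere non-principal.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\mu$ is a shift-invariant probability measure with $R\mu(O)=1$, then
\[
  \dim fR\mu=\min\{1,\dim R\mu\}.
\]
\item If $X$ is any subshift and $K=R(X)\subset O$, then
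$\dimH f(K)=\min\{1,\dimH K\}$.
\end{enumerate}
\end{theorem}

The closest earlier result known to us is that of Almarza \cite{Almarza}, who
proved the conjecture for Gibbs measures on transitive subshifts of finite type;
see also the survey \cite{Fraser}. Py\"or\"al\"a \cite{Pyorala} extended the
Bernoulli case to planar diagonal self-affine measures. For Cartesian products
with more than two factors, see \cite{HS,CS}. Theorem~\ref{thm:dimension} needs
no product structure and no mixing. It also does not need the linear
independence of the numbers $1/\log m_i$ over $\mathbb Q$, which is an open
question already for the bases $2,3,5$.

Condition \eqref{eq:independent} cannot simply be dropped. If $C$ is the set of
numbers with digits $0,1$ in base $4$, then $C\times C$ is invariant under
$\diag(16,4)$ and has dimension $1$, while $\dimH(C+C)=\log3/\log4$.
\medskip

We next ask how large a projection is in its own dimension. For self-similar
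sets with dense rotations, Farkas \cite{Farkas} showed that all projections are
null for the Hausdorff measure in the dimension of the set. Carpets can carry
much more measure than self-similar sets. Peres \cite{Peres} proved that a
Bedford--McMullen carpet with $\dimH K<\dimB K$ has non-$\sigma$-finite
Hausdorff measure in its dimension. Qiu and Wang \cite{QW} recently extended
this to subshifts with weak specification. We show that, below dimension one,
this property survives in every non-principal direction.

\begin{theorem}\label{thm:measure}
Let $d=2$ and assume \eqref{eq:independent}. Let $X$ have weak specification,
set $K=R(X)$, and suppose that $\gamma=\dimH K<1$. For every non-principal $w$,
\[
  \dimH K<\dimB K\quad\Longleftrightarrow\quad\HH^\gamma(\pi_wK)=\infty.
\]
In this case $\pi_wK$ is not $\sigma$-finite for $\HH^\gamma$, nor for the
Hausdorff measure with gauge $g_\beta(r)=r^\gamma\exp\{-(\log(1/r))^\beta\}$,
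for any $\beta\in(0,1)$.
\end{theorem}

For example, the theorem applies to $\Lambda=\diag(4,3)$ and the carpet with
digits $(0,0)$, $(2,0)$, $(0,2)$. As far as we know, it is new even for carpets.

The proof of Theorem~\ref{thm:measure} rests on the main idea of \cite{QW}.
There, independent blocks drawn from the measure of full dimension are
concatenated, and blocks from a second equilibrium state are inserted with
density of order $n^{\beta-1}$ at position $n$. This lowers the mass of
level-$k$ cubes by a factor $\exp(-ck^\beta)$, where $\beta$ can be as close to
$1$ as we please. We show that projecting in a prescribed direction costs only a
factor $\exp(k^{1-c_1})$, with $c_1>0$ independent of $\beta$. The gain
therefore exceeds the cost.

Theorem~\ref{thm:dimension} also uses independent blocks whose fibre sizes are
controlled at every factor level, as in \cite{FJS,QW}. Without specification the
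blocks cannot be joined inside the subshift, so we use them only as a reference
measure. Under that measure, the event that a point projects badly at many
scales is exponentially unlikely, at a rate independent of the block length.
Such an estimate passes to any ergodic measure.

The combination of a discretised Marstrand theorem with an irrational rotation
comes from \cite{PS}, and was developed further in \cite{HS,GMR}. For $d\ge3$ we
replace Marstrand's theorem by the restricted projection theorem of Gan, Guo and
Wang \cite{GGW}, which Algom and Shmerkin \cite{AS} have applied to self-similar
measures. The planar results do not depend on \cite{GGW}.

\begin{remark}
We do not treat maps into $\RR^k$ with $k\ge2$, and we do not know whether
Theorem~\ref{thm:measure} holds for $d\ge3$.
\end{remark}

\noindent\textbf{Structure of the manuscript.}
Section~\ref{sec:prelim} collects known results and derives the two theorems
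from Propositions~\ref{prop:local} and~\ref{prop:mass}.
Section~\ref{sec:discrete} contains the discretised projection estimate, and
Section~\ref{sec:local} uses it to prove Proposition~\ref{prop:local}.
Section~\ref{sec:blocks} studies the pressure function and the associated random
blocks. Section~\ref{sec:mass} proves Proposition~\ref{prop:mass}.

\section{Preliminaries and reduction of the main theorems}\label{sec:prelim}

Logarithms are natural, $\{t\}$ is the fractional part of $t$, and
$t_+=\max\{t,0\}$. We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if also
$B\lesssim A$. The constant $C$ may depend on parameters that have been fixed,
but never on the scale or on the words involved. We put
$x|_a^b=x_{a+1}\cdots x_b$ and $x|b=x|_0^b$, and $[I]$ denotes the cylinder of a
word $I$.

\subsection{Factor maps and approximate cubes}

For $1\le i\le d+1$, let $\tau_i$ delete the first $i-1$ coordinates of a digit,
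a word or a sequence. Thus $\tau_1$ is the identity and $\tau_{d+1}$ is
constant. For an ergodic measure $\mu$, let $h_i$ be the entropy of $\tau_i\mu$,
and set
\[
  s_i=\frac{h_i-h_{i+1}}{\log m_i}\in[0,1],\qquad s(\mu)=s_1+\cdots+s_d.
\]
For $t\ge0$, put
\[
  n_i(t)=\lfloor t/\log m_i\rfloor,\qquad \omega_i(t)=\{t/\log m_i\},
  \qquad\text{so that}\quad m_i^{-n_i(t)}=e^{-t}m_i^{\omega_i(t)}.
\]
We call $\omega(t)=(\omega_i(t))_{i\le d}$ the \emph{phase}. The
\emph{approximate cube} $Q_t(x)$ is the set of $y\in\cA^{\NN}$ such that, for
each $i$, the $i$-th coordinates of $y_j$ and $x_j$ agree for all $j\le n_i(t)$.
These cubes form nested partitions, and $R(Q_t(x))$ has diameter at most
$\sqrt d\,m_1e^{-t}$.

\begin{proposition}[\cite{KP}; see also \cite{FH}]\label{prop:KP}
If $\mu$ is ergodic, then $R\mu$ has local dimension $s(\mu)$ almost everywhere.
Every subshift $X$ carries an ergodic measure $\mu$ with $s(\mu)=\dimH R(X)$.
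\end{proposition}

Suppose now that $d=2$, and write $\theta=\log m_2/\log m_1$ and $Y=\tau_2X$.
For $v\in\cL_N(Y)$ and $q\in[0,1]$, let
\begin{gather*}
  Z(v)=\#\{I\in\cL_N(X):\tau_2I=v\},\\
  S_N(q)=\sum_{v\in\cL_N(Y)}Z(v)^q,\qquad
  P(q)=\lim_{N\to\infty}\frac1N\log S_N(q).
\end{gather*}
The function $Z$ is submultiplicative. For an invariant measure $\nu$ on $Y$,
let $h(\nu)$ be its entropy and put
$\alpha(\nu)=\inf_N N^{-1}\int\log Z(y|N)\,d\nu(y)$.

\begin{proposition}\label{prop:known}
Let $d=2$, let $X$ have weak specification, and set $K=R(X)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $q\in[0,1]$, the maximum of $h(\nu)+q\alpha(\nu)$ equals $P(q)$ and is
attained at a unique measure $\nu_q$. Moreover
\begin{equation}\label{eq:gibbs}
  \nu_q[v]\asymp Z(v)^qe^{-NP(q)}\quad(v\in\cL_N(Y)),
  \qquad S_N(q)\asymp e^{NP(q)}.
\end{equation}
\item $\dimH K=P(\theta)/\log m_2$ and
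$\dimB K=(\theta P(1)+(1-\theta)P(0))/\log m_2$.
\item If $\dimH K=\dimB K=\gamma$, then $\HH^\gamma(K)<\infty$.
\end{enumerate}
\end{proposition}

Part (i) is \cite[Theorem~5.5 and Lemma~5.7]{Feng}. For the Hausdorff dimension
in (ii) see \cite{KP,KPsofic,Feng}. The box dimension formula and (iii) are
\cite[Proposition~3.3 and Theorem~1.1]{ZFeng}.

\subsection{A reduction of Theorems~\ref{thm:dimension} and~\ref{thm:measure}}

\begin{proposition}\label{prop:local}
Let $f$ and $O$ be as in Theorem~\ref{thm:dimension}, let $\mu$ be ergodic, and
let $\kappa\in(0,1)$. There is a Borel set $G$ with $\mu(G)>1-\kappa$ such that
every point of $O$ has a neighbourhood $U$ with the following property. If
$F\subset\RR$ is Borel and $\mu(G\cap R^{-1}(U\cap f^{-1}F))>0$, then
\[
  \dimH F\ge\min\{1,s(\mu)\}-(8d+3)\kappa.
\]
\end{proposition}

\begin{proposition}\label{prop:mass}
In the setting of Theorem~\ref{thm:measure}, suppose that $\dimH K<\dimB K$.
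There is $\beta_0<1$ such that, for every $\beta\in(\beta_0,1)$ and every
non-principal $w$, there are $c>0$ and a nonzero finite Borel measure $\lambda$
on $\pi_wK$ with
\[
  \lambda(B)\le m_2^{-\gamma k}\exp(-ck^\beta)
\]
for all large $k$ and all intervals $B$ of length $m_2^{-k}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:dimension} based on
Proposition~\ref{prop:local}]
The upper bounds hold because $f$ is locally Lipschitz. Suppose that $\mu$ is
ergodic and $fR\mu(F)>0$, and take $\kappa<fR\mu(F)$. Countably many of the
neighbourhoods $U$ cover $O$, so Proposition~\ref{prop:local} applies to $F$ and
one of them. Letting $\kappa\to0$ gives $\dimH F\ge\min\{1,s(\mu)\}$. With
Proposition~\ref{prop:KP}, this proves (ii) and the ergodic case of (i).

For general $\mu$, let $\mu_x$ be the ergodic component of $x$, and let $s_*$ be
the essential infimum of $s(\mu_x)$. If $fR\mu(F)>0$, then $fR\mu_x(F)>0$ for a
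set of $x$ of positive measure. Hence $\dim fR\mu\ge\min\{1,s_*\}$, and it
remains to check that $\dim R\mu\le s_*$.

Let $a>s_*$ and $\eps>0$. By the Shannon--McMillan--Breiman theorem,
$-n^{-1}\log\tau_i\mu[\tau_ix|n]$ tends to the entropy of $\tau_i\mu_x$ almost
everywhere. So there are a compact set $E$ of positive measure and numbers
$\bar h_i$, with $\bar h_{d+1}=0$ and
$\sum_i(\bar h_i-\bar h_{i+1})/\log m_i<a$, such that these quantities are
within $\eps$ of $\bar h_i$ for all $x\in E$ and all large $n$. A word
$\tau_{i+1}x|n$ then has at most $\exp(n(\bar h_i-\bar h_{i+1}+2\eps))$ lifts
$\tau_ix|n$ with $x\in E$. Choosing the coordinates in the order $d,\ldots,1$,
we find that $E$ meets $\lesssim e^{(a+3d\eps)t}$ cubes $Q_t$. Thus
$\dim R\mu\le\dimH R(E)\le a+3d\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure} based on
Proposition~\ref{prop:mass}]
If the two dimensions agree, then $\HH^\gamma(\pi_wK)<\infty$ by
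Proposition~\ref{prop:known}(iii). Otherwise, given $\beta\in(0,1)$, apply
Proposition~\ref{prop:mass} with an exponent larger than $\beta$ and $\beta_0$.
Then $\lambda(B)/g_\beta(|B|)\to0$ uniformly as the length $|B|$ of the interval
$B$ tends to zero. Hence every set of finite $\HH^{g_\beta}$ measure is
$\lambda$-null, and countably many such sets cannot cover $\pi_wK$. The same
follows for $\HH^\gamma$, since $g_\beta(r)\le r^\gamma$.
\end{proof}

\section{Phases and discretised projections}\label{sec:discrete}

When a cube $Q_t$ is rescaled to unit size, the functional $\pi_w$ becomes a
multiple of $\pi_a$, where $a_i=w_im_i^{\omega_i(t)}$. This section shows that
the phases supply enough directions for a Marstrand-type estimate.

Let $\mathbb H$ be the closure of the line $\{(t/\log m_i)_{i\le d}:t\in\RR\}$
in $\RR^d/\mathbb Z^d$. It is a subtorus, and it projects onto each coordinate
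circle. Let $\mathfrak h\subset\RR^d$ be its Lie algebra.

\begin{lemma}\label{lem:phase}
There is $H\in\mathfrak h\cap[-1,1]^d$ such that the numbers
$\chi_i=H_i\log m_i$ are distinct. For all but countably many $L>0$, the
sequence $(\omega(kL))_{k\ge0}$ is equidistributed in $\mathbb H$.
\end{lemma}

\begin{proof}
The image of $\mathfrak h$ in the coordinates $i\ne j$ is a rational subspace
containing $(1/\log m_i,1/\log m_j)$. By \eqref{eq:independent} it is $\RR^2$.
So each equation $H_i\log m_i=H_j\log m_j$ defines a proper subspace of
$\mathfrak h$, and we take $H$ outside these subspaces.

If $\mathbf n\in\mathbb Z^d$ defines a nontrivial character of $\mathbb H$, then
$\sum_i\mathbf n_i/\log m_i\ne0$. By Weyl's criterion it suffices that $L$ times
each of these countably many numbers is not an integer.
\end{proof}

Fix $H$, and put $\Gamma(\xi)=(e^{\chi_1\xi},\ldots,e^{\chi_d\xi})$ for
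$\xi\in[0,1]$. By Vandermonde's formula,
$\det(\Gamma,\Gamma',\ldots,\Gamma^{(d-1)})$ never vanishes. So $\Gamma$ is the
derivative of a non-degenerate curve, and the rank-one case of
\cite[Theorem~2.1]{GGW} gives the following.

\begin{proposition}[Gan--Guo--Wang]\label{prop:GGW}
For $a\in(0,1)$ and $\eta>0$ there is $\eps>0$ such that the following holds for
all small $\delta$. For each $\xi$ in a $\delta$-net of $[0,1]$, tile the unit
ball by slabs of thickness $\delta$ orthogonal to $\Gamma(\xi)$. Let
$\mathcal W$ be a collection of these slabs. Let $\nu$ be a measure on the unit
ball with $\nu(B(z,r))\le r^a$ for all $z$ and $r$. If every point of the
support of $\nu$ lies in at least $\delta^{\eps-1}$ members of $\mathcal W$,
then $\#\mathcal W\ge\nu(\RR^d)\,\delta^{-1-a+\eta}$.
\end{proposition}

Given $s,\kappa,C,\delta$ and a finite set $E\subset\RR^d$, call $z\in E$
\emph{heavy} for a vector $b\in\RR^d$ if
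\begin{equation}\label{eq:heavy}
  \#\{z'\in E:|b\cdot(z-z')|\le C\delta\}\ge\delta^{-(s-1)_+-\kappa}.
\end{equation}

\begin{lemma}\label{lem:heavy}
For $s\in[0,d]$ and $\kappa\in(0,1)$ there is $c\in(0,1)$ such that the
following holds for every $C\ge1$ and all $\delta$ small enough in terms of $C$.
If $E\subset B(0,C)$ satisfies
\begin{equation}\label{eq:nonconc}
  \#(E\cap B(z,r))\le\delta^{-c}(r/\delta)^s\qquad(z\in\RR^d,\ r\ge\delta),
\end{equation}
then
\[
  \int_0^1\#\{z\in E:z\text{ is heavy for }\Gamma(\xi)\}\,d\xi\le\delta^{c-s}.
\]
\end{lemma}

\begin{proof}
Note that $\#E\lesssim\delta^{-s-c}$.

First let $d=2$. Since $\chi_1\ne\chi_2$, the set of $\xi$ with
$|\Gamma(\xi)\cdot y|\le C\delta$ has length $\lesssim\delta/|y|$. Summing over
dyadic values of $|z-z'|$ and using \eqref{eq:nonconc}, we see that for each $z$
the left side of \eqref{eq:heavy}, with $b=\Gamma(\xi)$, has integral
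$\lesssim\delta^{-c-(s-1)_+}\log(1/\delta)$. By Markov's inequality, the
integral in the lemma is $\lesssim\delta^{-s-2c+\kappa}\log(1/\delta)$. So
$c=\kappa/4$ works.

Now let $d\ge3$. If $s\le\kappa/2$, take $c=\kappa/16$; then
$\#E<\delta^{-\kappa}$ and no point is heavy. Otherwise put
$a=\min\{1,s\}-\kappa/2$. Let $\eps$ be given by Proposition~\ref{prop:GGW} with
$\eta=\kappa/8$, and set $c=\min\{\eps/4,\kappa/16\}$.

Suppose the conclusion fails. Let $E'$ consist of the points that are heavy for
a set of $\xi$ of length at least $\delta^{3c}$. The other points contribute
$\lesssim\delta^{2c-s}$ to the integral, so $\#E'\ge\delta^{c-s}/2$. Spread mass
$\delta^{s+c}$ uniformly on each ball $B(z,\delta)$, $z\in E'$, and call the sum
$\nu$. Then $\nu(\RR^d)\ge\delta^{2c}/2$. By \eqref{eq:nonconc} we have
$\nu(B(z,r))\lesssim\min\{1,r^s\}\le r^a$ for all $r>0$.

For $\xi$ in a $\delta$-net, select the slabs orthogonal to $\Gamma(\xi)$ whose
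$C'\delta$-neighbourhood contains at least $\delta^{-(s-1)_+-\kappa}$ points of
$E$. If $C'$ is a large enough constant, every point of the support of $\nu$
lies in $\gtrsim\delta^{3c-1}$ selected slabs. After a fixed dilation and
normalisation, Proposition~\ref{prop:GGW} shows that the number of selected
slabs is
\[
  \gtrsim\delta^{2c-1-a+\kappa/8}\ge\delta^{-1-a+\kappa/4}.
\]
On the other hand, each point of $E$ is close to boundedly many slabs in each
direction. So the number of selected slabs is
\[
  \lesssim\delta^{-1}\,\#E\,\delta^{(s-1)_++\kappa}
  \lesssim\delta^{-1-a+\kappa/2-c}.
\]
For small $\delta$ the two bounds are incompatible.
\end{proof}

\section{Proof of Proposition~\ref{prop:local}}\label{sec:local}

We first compare $\mu$ with a measure that has independent blocks. We then
divide the scales into steps, and show that a typical point is heavy at few of
them. Finally we count the cubes that $f$ maps into a given interval.

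Write $s=s(\mu)$, and let $c$ be given by Lemma~\ref{lem:heavy}. Set
\begin{equation}\label{eq:constants}
  \Delta=7d^2\frac{\log m_1}{\log m_d}+1,\qquad
  \eps_1=\frac{c}{4d},\qquad
  \eps=\min\Bigl\{\frac{\kappa\eps_1}{4},\frac{c\kappa}{16\Delta}\Bigr\}.
\end{equation}

\subsection{Independent blocks}

For a digit $a$ with $\mu[a]>0$, define
\[
  p_i(a)=\frac{\tau_i\mu[\tau_ia]}{\tau_{i+1}\mu[\tau_{i+1}a]},\qquad
  \phi_i(a)=|\log p_i(a)+s_i\log m_i|,\qquad
  \phi=\sum_{i=1}^d\phi_i.
\]
Thus $p_i(a)$ is the conditional probability of the $i$-th coordinate of $a$
given the later ones. Both $p_i$ and $\phi_i$ are functions of $\tau_ia$. We set
$\phi_i=\infty$ where $\tau_i\mu[\tau_ia]=0$.

Words of length $N$ can be regarded as digits for the matrix $\Lambda^N$. This
does not change $R$, $s_i$, $\mathbb H$ or $\Delta$. If we replace $H$ by $H/N$,
it does not change $\Gamma$ either, so $c$, $\eps_1$ and $\eps$ are unaffected.
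By the $L^1$ form of the Shannon--McMillan--Breiman theorem for the measures
$\tau_i\mu$, the function $\phi$ of the new alphabet has integral $o(N)$. We
pass to a large $N$, keeping the notation, and may therefore assume that
$\int\phi(x_1)\,d\mu<\eps^2\log m_d$.

The measure $\mu$ need not be ergodic for the new shift. However, we still have
$-n^{-1}\log\mu[x|n]\to h_1$ almost everywhere, and $R\mu$ still has local
dimension $s$. By Birkhoff's theorem and Markov's inequality, the set
\[
  G=\Bigl\{x:\lim_{n\to\infty}\frac1n\sum_{j\le n}\phi(x_j)<\eps\log m_d\Bigr\}
\]
has measure greater than $1-\eps>1-\kappa$.

Let $\rho$ be the Bernoulli measure with weights $\mu[a]=\prod_ip_i(a)$. Since
$-\log\mu[a]\le h_1+\phi(a)$, almost every $x\in G$ satisfies
\begin{equation}\label{eq:compare}
  \mu[x|n]\le m_d^{2\eps n}\rho[x|n]\qquad\text{for all large }n.
\end{equation}

\subsection{Steps and windows}

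Fix $z_0\in O$, and put
\[
  w=\nabla f(z_0),\qquad C=1+dm_1^2(1+|w|),\qquad
  b(\omega)=(w_im_i^{\omega_i})_{i\le d}\quad(\omega\in[0,1)^d).
\]
Take $L\ge2\log m_1$ as in Lemma~\ref{lem:phase}, large in terms of everything
chosen so far. Implied constants below do not depend on $L$. Set
$\delta=e^{-L}$, $t_k=kL$ and $N_i=\lceil L/\log m_i\rceil$. Let $U\subset O$ be
a ball around $z_0$ on which $|\nabla f-w|\le\delta$.

The $i$-th \emph{window} of step $k$ is the set of integers
\[
  W_{i,k}=(n_i(t_k),n_i(t_k)+N_i].
\]
For $x\in\cA^{\NN}$, write the restriction of $\tau_ix$ to $W_{i,k}$ as
$(u_i,V_i)$. Here $u_i$ is the word of $i$-th coordinates, and $V_i$ is the
restriction of $\tau_{i+1}x$. Put
\[
  V^k(x)=(V_1,\ldots,V_d),\qquad
  z^k(x)=\Bigl(\sum_{j=1}^{N_i}u_{i,j}m_i^{-j}\Bigr)_{i\le d}.
\]
The cube $Q_{t_k}(x)$ and the point $z^k(x)$ determine $Q_{t_{k+1}}(x)$.

There is $k_0$ such that $n_i(t_k)+N_i\le n_{i+1}(t_k)$ for $k\ge k_0$ and
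$i<d$. For such $k$ the $d$ windows are disjoint, and $V^k(x)$ is determined by
$Q_{t_k}(x)$.

Suppose that $x,x'$ lie in the same cube $Q_{t_k}$ and that $Rx,Rx'\in U$. The
$i$-th coordinate of $Rx-Rx'$ is $e^{-t_k}m_i^{\omega_i(t_k)}$ times a number
within $\delta$ of $z^k(x)_i-z^k(x')_i$. The mean value theorem therefore gives
\begin{equation}\label{eq:linearise}
  |b(\omega(t_k))\cdot(z^k(x)-z^k(x'))|
  \le e^{t_k}|f(Rx)-f(Rx')|+(C-1)\delta.
\end{equation}

Call step $k$ \emph{typical} for $x$ if
\begin{equation}\label{eq:typical}
  \sum_{j\in W_{i,k}}\phi_i(x_j)\le\eps_1L\qquad(1\le i\le d).
\end{equation}
The $i$-th condition involves only $(u_i,V_i)$. For given $V=(V_1,\ldots,V_d)$,
let $E(V)\subset[0,1]^d$ be the set of points $z$ arising from words $u_i$ that
satisfy \eqref{eq:typical}. It is a Cartesian product, and it does not depend
on $k$.

If $u_i$ satisfies \eqref{eq:typical}, then its last $N_i-j$ letters have
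conditional $\rho$-probability at least $\delta^{\eps_1}m_i^{-(N_i-j)s_i}$,
given $V_i$. So at most $\delta^{-\eps_1}m_i^{(N_i-j)s_i}$ such words share a
prefix of length $j$. Multiplying over $i$, we obtain
\begin{equation}\label{eq:EV}
  \#(E(V)\cap B(z,r))\lesssim\delta^{-c/4}(r/\delta)^s\qquad(r\ge\delta).
\end{equation}
Condition \eqref{eq:typical} also bounds these probabilities from above. For
$k\ge k_0$ the windows are independent under $\rho$, and so
\begin{equation}\label{eq:atom}
  \rho(z^k=z\mid V^k=V)\le\delta^{s-c/4}\qquad(z\in E(V)).
\end{equation}

A typical step $k\ge k_0$ is \emph{heavy} for $x$ if $z^k(x)$ is a heavy point
of $E(V^k(x))$ for $b(\omega(t_k))$. Otherwise it is \emph{good}.

\subsection{The frequency of good steps}

\begin{lemma}\label{lem:frequency}
For $\mu$-almost every $x\in G$ and all large $M$, at most $4\kappa M$ of the
steps $k<M$ fail to be good.
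\end{lemma}

\begin{proof}
Put $n=\lfloor2ML/\log m_d\rfloor$. All windows of the steps $k<M$ lie in
$[1,n]$.

\emph{Steps that are not typical.} For each $i$, a position belongs to at most
two windows $W_{i,k}$. For $x\in G$ and large $M$, the sums in
\eqref{eq:typical} thus add up to at most $2n\eps\log m_d\le4\eps ML$. Hence at
most $4\eps M/\eps_1\le\kappa M$ steps are not typical.

\emph{Exceptional phases.} The law of $V^k$ under $\rho$ is the same for all
$k\ge k_0$. Taking expectation with respect to this law, set
\[
  \Phi(\omega)=\delta^{s-c/4}\,
  \EE\,\#\{z\in E(V):z\text{ is heavy for }b(\omega)\}.
\]
By \eqref{eq:atom}, step $k$ is heavy with $\rho$-probability at most
$\Phi(\omega(t_k))$.

Fix $\omega\in\mathbb H$. As $\xi$ runs over $[0,1]$, each coordinate
$\{\omega_i+\xi H_i\}$ jumps at most once. So $[0,1]$ splits into at most $d+1$
intervals, on each of which $b(\omega+\xi H)=D\Gamma(\xi)$ for a fixed diagonal
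matrix $D$. The entries of $D$ have absolute value between $|w_i|/m_1$ and
$|w_i|m_1^2$. A point $z\in E(V)$ is heavy for $D\Gamma(\xi)$ exactly when
$Dz\in DE(V)$ is heavy for $\Gamma(\xi)$. By \eqref{eq:EV}, and since $L$ is
large, Lemma~\ref{lem:heavy} applies to $DE(V)$. Translation invariance of Haar
measure now gives
\[
  \int_{\mathbb H}\Phi
  =\int_{\mathbb H}\int_0^1\Phi(\omega+\xi H)\,d\xi\,d\omega
  \le(d+1)\delta^{3c/4}.
\]
Call $\omega$ \emph{exceptional} if $\Phi(\omega)\ge\delta^{c/2}$. These phases
have Haar measure at most $(d+1)\delta^{c/4}<\kappa$. So does their closure,
because $\Phi$ is upper semicontinuous off the null set where some $\omega_i$
vanishes. By equidistribution, for large $M$ at most $\kappa M$ steps $k<M$ have
an exceptional phase.

\emph{The remaining heavy steps.} Let $\mathcal E_M$ be the event that at least
$\kappa M$ steps $k<M$ are heavy and have a non-exceptional phase. It depends
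only on $x|n$. For each $i'$, a given window meets at most
$7\log m_1/\log m_d$ of the windows $W_{i',k'}$. So the windows of one step meet
those of at most $\Delta-1$ other steps. Any $\kappa M$ steps therefore include
$\kappa M/\Delta$ steps with pairwise disjoint windows, and these are
independent under $\rho$. Thus
\[
  \rho(\mathcal E_M)\le2^M\exp\Bigl(-\frac{c\kappa}{2\Delta}ML\Bigr).
\]
The part of $\mathcal E_M$ on which the inequality in \eqref{eq:compare} holds
has $\mu$-measure at most
\[
  e^{4\eps ML}\rho(\mathcal E_M)
  \le2^M\exp\Bigl(-\frac{c\kappa}{4\Delta}ML\Bigr),
\]
by \eqref{eq:constants}. This is summable in $M$, since $L$ is large. By the
Borel--Cantelli lemma, almost every $x\in G$ lies in only finitely many
$\mathcal E_M$.

Altogether at most $k_0+3\kappa M$ steps fail to be good.
\end{proof}

\subsection{Completion of the proof}

Let $G_{M_0}$ be the set of $x\in G\cap R^{-1}U$ such that, for all $M\ge M_0$,
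the conclusion of Lemma~\ref{lem:frequency} holds and
$\mu(Q_{t_M}(x))\le e^{-(s-\kappa)t_M}$. By Proposition~\ref{prop:KP}, these
sets exhaust $G\cap R^{-1}U$ up to a null set.

Fix $M\ge M_0$ and an interval $B$ of length $e^{-t_M}$. We count the cubes
$Q_{t_M}(x)$ with $x\in G_{M_0}$ and $f(Rx)\in B$. First prescribe which steps
$k<M$ are good; there are at most $2^M$ choices. Then choose the cubes
$Q_{t_1}(x),Q_{t_2}(x),\ldots$ in turn.

At a step that is not good there are at most $\prod_im_i^{N_i}\le e^{2dL}$
choices. Consider a good step $k$, with $Q_{t_k}$ already chosen. Let $x$ be one
of the points being counted, and let $x'$ be any other. Both $z^k(x)$ and
$z^k(x')$ lie in $E(V^k(x))$, and \eqref{eq:linearise} gives
\[
  |b(\omega(t_k))\cdot(z^k(x)-z^k(x'))|\le C\delta.
\]
Since $z^k(x)$ is not heavy, there are at most $\delta^{-(s-1)_+-\kappa}$
choices for $z^k(x')$, and hence for the next cube.

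We may assume that $2\le e^{\kappa L}$. The number of cubes is then at most
$\exp\{((s-1)_++(8d+2)\kappa)t_M\}$. Multiplying by the bound on their masses
gives
\[
  \mu(G_{M_0}\cap(fR)^{-1}B)\le|B|^{\min\{1,s\}-(8d+3)\kappa}.
\]
If $F$ is as in Proposition~\ref{prop:local}, then $G_{M_0}\cap(fR)^{-1}F$ has
positive measure for some $M_0$. The mass distribution principle completes the
proof.\qed

\section{The pressure function and random blocks}\label{sec:blocks}

From now on $d=2$, the subshift $X$ has weak specification with bound $p$, and
$\gamma=\dimH K<\min\{1,\dimB K\}$. The strict convexity in the next lemma is
the planar case of the rigidity argument in \cite[Section~6]{QW}.

\begin{lemma}\label{lem:pressure}
The function $P$ is $C^1$ and strictly convex on $(0,1)$. For $q\in(0,1)$,
\[
  P'(q)=\alpha(\nu_q),\qquad P(q)>\max\{P(0),qP(1)\}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:known}(i), $P$ is convex and $\alpha(\nu_q)$ is a
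subgradient at $q$. Let $q\to q_0\in(0,1)$. Both $h$ and $\alpha$ are upper
semicontinuous, and $h(\nu_q)+q\alpha(\nu_q)\to P(q_0)$. Hence every limit point
of $\nu_q$ equals $\nu_{q_0}$, and $\alpha(\nu_q)\to\alpha(\nu_{q_0})$. So $P$
is $C^1$ with the stated derivative.

Suppose that $P$ is affine on $[q,q']\subset(0,1)$. Then
$P(q')=h(\nu_q)+q'\alpha(\nu_q)$, so $\nu_q=\nu_{q'}$. Comparing the two
estimates \eqref{eq:gibbs} gives $Z(v)\asymp e^{NP'(q)}$ for $v\in\cL_N(Y)$.
Then $P$ is affine on $[0,1]$, and $\dimH K=\dimB K$ by
Proposition~\ref{prop:known}(ii). This contradicts our assumption.

Finally, $P(q)$ is nondecreasing and $P(q)/q$ is nonincreasing. If $P(q)=P(0)$
or $P(q)=qP(1)$, then $P$ would be affine on $[0,q]$ or on $[q,1]$.
\end{proof}

For $q\in(0,1)$, define a probability distribution on $\cL_N(X)$ by
\[
  \PP_{N,q}(I)=\frac{\nu_q[\tau_2I]}{Z(\tau_2I)}.
\]
Under it, $\tau_2I$ has law $\nu_q$. By \eqref{eq:gibbs}, the variables
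$-\log\nu_q[\tau_2I]$ and $\log Z(\tau_2I)$ are nonnegative and $O(N)$. By
subadditivity,
\begin{equation}\label{eq:means}
  \EE(-\log\nu_q[\tau_2I])\ge Nh(\nu_q),\qquad
  \EE\log Z(\tau_2I)\ge N\alpha(\nu_q).
\end{equation}
We also need to control short subwords of a block. For $\mathcal B\subset
\cL_n(X)$, let $\mathcal B_V$ be the set of $J\in\mathcal B$ with $\tau_2J=V$.

\begin{lemma}\label{lem:subword}
For $0\le a\le N-n$ and $\mathcal B\subset\cL_n(X)$,
\[
  \PP_{N,q}(I|_a^{a+n}\in\mathcal B)
  \lesssim e^{-nP(q)}\sum_{V\in\cL_n(Y)}(\#\mathcal B_V)^q.
\]
\end{lemma}

\begin{proof}
Write $v\in\cL_N(Y)$ as $v'Vv''$, where $v'$ has length $a$ and $V$ has length
$n$. Let $Z_{\mathcal B}(v)$ count the lifts of $v$ whose middle part lies in
$\mathcal B$. Then $Z_{\mathcal B}(v)$ is at most $Z(v)$, and at most
$Z(v')\,\#\mathcal B_V\,Z(v'')$. Since $q<1$, \eqref{eq:gibbs} bounds the
probability by a constant times
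\begin{align*}
  e^{-NP(q)}\sum_vZ(v)^{q-1}Z_{\mathcal B}(v)
  &\le e^{-NP(q)}\sum_vZ_{\mathcal B}(v)^q\\
  &\le e^{-NP(q)}S_a(q)S_{N-a-n}(q)\sum_V(\#\mathcal B_V)^q.
\end{align*}
A second use of \eqref{eq:gibbs} finishes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:mass}}\label{sec:mass}

In this section a \emph{level-$k$ cube} means a cube $Q_t$ with $t=k\log m_2$.
It prescribes the first $\lfloor\theta k\rfloor$ digits, and the second
coordinates of the first $k$ digits.

We begin with constants that do not depend on $\beta$ or $w$. Put
$\alpha_0=P'(\theta)$, and fix $\eps\in(0,\theta/2)$ with
\begin{equation}\label{eq:eps}
  \eps(2+\log m_1)\le\tfrac12(1-\gamma)\log m_2.
\end{equation}
Choose $\zeta>0$ such that $[\theta-\zeta,\theta+2\zeta]\subset(0,1)$ and
$|P'-\alpha_0|\le\eps/2$ on this interval. By \eqref{eq:independent} and Baker's
theorem on linear forms in logarithms \cite[Theorem~3.1]{Baker}, there is
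$A\ge1$ with
\begin{equation}\label{eq:baker}
  \operatorname{dist}(n\theta,\mathbb Z)\ge n^{-A}\qquad(n\ge2).
\end{equation}
Now fix a non-principal $w$, and $\beta\in(3/4,1)$ such that $q=\theta^\beta$ is
at most $\theta+\zeta$. Implied constants may depend on $\beta$ and $w$.

\subsection{Measure construction}

The construction is a variant of that in \cite[Section~5]{QW}. For $r\ge1$, put
\[
  b_r=\frac{r(r+1)}2,\qquad
  q_r=\begin{cases}
    q,&\lfloor r^{2\beta-1}\rfloor>\lfloor(r-1)^{2\beta-1}\rfloor,\\
    \theta,&\text{otherwise},
  \end{cases}
\]
and let $b_0=0$. Summation by parts gives
\begin{equation}\label{eq:schedule}
  \sum_{r:\ b_r\le n,\ q_r=q}r=c_\beta n^\beta+O(\sqrt n),\qquad
  c_\beta=2^\beta\Bigl(1-\frac1{2\beta}\Bigr).
\end{equation}
Let $I_1,I_2,\ldots$ be independent random words, where $I_r$ has law
$\PP_{r,q_r}$. We build a random point $x\in X$ inductively. Suppose the
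admissible word $x|b_{r-1}$ has been defined. By a fixed rule, choose a word
$W_r$ of length at most $p$ such that $(x|b_{r-1})W_rI_r$ is admissible. Let
$x|b_r$ be the first $b_r$ letters of this word.

The truncation prevents the lengths of the joining words from accumulating. The
word $I_r$ occupies $(b_{r-1},b_r]$, up to a shift by at most $p$ places and the
loss of at most $p$ letters. In particular, $x|_{b_{r-1}}^{b_r}$ determines
$I_r$ up to $C_1=(p+1)(\#\cA)^p$ possibilities. The same holds for their images
under $\tau_2$.

\subsection{The mass of approximate cubes}

Define
\[
  \mathcal I_k=-\sum_{r:\ b_r\le\theta k}\log\PP_{r,q_r}(I_r)
  \;-\sum_{r:\ \theta k\le b_{r-1},\ b_r\le k}\log\nu_{q_r}[\tau_2I_r].
\]

\begin{lemma}\label{lem:gain}
For every level-$k$ cube $Q$ and every $T\in\RR$,
\begin{equation}\label{eq:cube}
  \PP(x\in Q,\ \mathcal I_k\ge T)\le C_1^{\sqrt{2k}}e^{-T}.
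\end{equation}
There is $c_2>0$ such that, almost surely,
$\mathcal I_k\ge kP(\theta)+c_2k^\beta$ for all large $k$.
\end{lemma}

\begin{proof}
Consider the list of the words $I_r$ in the first sum and the words $\tau_2I_r$
in the second. Each value of this list has probability $e^{-\mathcal I_k}$. The
list has at most $\sqrt{2k}$ entries, so at most $C_1^{\sqrt{2k}}$ values are
compatible with $x\in Q$. This proves \eqref{eq:cube}.

The blocks containing the positions $\theta k$ and $k$ have length $O(\sqrt k)$.
Hence \eqref{eq:means} and \eqref{eq:schedule} give
\begin{align*}
  \EE\,\mathcal I_k
  &\ge\sum_{b_r\le k}r\,h(\nu_{q_r})
     +\sum_{b_r\le\theta k}r\,\alpha(\nu_{q_r})-O(\sqrt k)\\
  &=kP(\theta)+c_\beta k^\beta
    \bigl\{h(\nu_q)-h(\nu_\theta)
      +\theta^\beta(\alpha(\nu_q)-\alpha(\nu_\theta))\bigr\}-O(\sqrt k).
\end{align*}
Since $q=\theta^\beta$, the expression in braces equals
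$P(q)-P(\theta)-(q-\theta)P'(\theta)$. This is positive by
Lemma~\ref{lem:pressure}.

The terms of $\mathcal I_k$ are independent, and the squares of their ranges sum
to $O(k^{3/2})$. By Hoeffding's inequality, a deviation from the mean by a fixed
multiple of $k^\beta$ has probability at most $2\exp(-c'k^{2\beta-3/2})$ for
some $c'>0$. This is summable, because $\beta>3/4$.
\end{proof}

\subsection{Collisions}

We show that, at all but a few steps, the level-$k$ cube of $x$ and the value
$\pi_wRx$ determine the next cube. For $2^j\le k<2^{j+1}$, put
\[
  \ell=\Bigl\lfloor\frac{j\log2}{A\log m_2}\Bigr\rfloor,\qquad
  \delta=m_2^{-\ell},\qquad
  \ell'=\lceil\theta\ell\rceil,\qquad
  \ell''=\lceil\eps\ell\rceil.
\]
Then $\delta^{-A}\le2^j$, $\delta\asymp k^{-1/A}$ and $m_1^{-\ell'}\le\delta$.
We only consider large $j$, so that $\ell''<\ell'$ and
$\lfloor\theta k\rfloor+\ell'\le k$.

Let $(J,v)\in\cL_{\ell'}(X)\times\cL_\ell(Y)$. Write $u$ for the word of first
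coordinates of $J$, and put
\[
  V=\tau_2J,\qquad
  z=\Bigl(\sum_iu_im_1^{-i},\ \sum_iv_im_2^{-i}\Bigr).
\]
The pair $(J,v)$ is \emph{regular} if
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $Z(V)\le e^{\ell'(\alpha_0+\eps)}$ and $Z(v)\ge e^{\ell(\alpha_0-\eps)}$;
\item neither $u_2\cdots u_{\ell''+1}$ nor $v_2\cdots v_{\ell''+1}$ is a
constant word.
\end{enumerate}
A regular pair \emph{collides at $k$} if there is a regular pair $(J',v')$ with
$V'=V$ and $(u_1',v_1')\ne(u_1,v_1)$ such that
\begin{equation}\label{eq:collide}
  \bigl|w_1m_1^{\{\theta k\}}(z_1-z_1')+w_2(z_2-z_2')\bigr|
  \le(1+m_1|w_1|+|w_2|)\delta.
\end{equation}

\begin{lemma}\label{lem:collide}
Each regular pair collides at $\lesssim2^j\delta^{(1-\gamma)/2}$ of the integers
$k\in[2^j,2^{j+1})$.
\end{lemma}

\begin{proof}
Let $D$ be the first denominator of a convergent of $\theta$ with
$D\ge1/\delta$. Applying \eqref{eq:baker} to the preceding denominator gives
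$D\le\delta^{-A}\le2^j$. Modulo one, any $D$ consecutive points $\theta k$ lie
within $1/D$ of distinct points of a translate of $D^{-1}\mathbb Z$. So an
interval $B$ with $|B|\ge\delta$ contains at most $D|B|+3\le4D|B|$ of them.
Therefore
\begin{equation}\label{eq:rotation}
  \#\{k\in[2^j,2^{j+1}):\{\theta k\}\in B\}\le8\cdot2^j|B|.
\end{equation}

By (R1) and \eqref{eq:gibbs}, the number of possible partners $(J',v')$ is at
most
\[
  Z(V)\,S_\ell(\theta)\,e^{-\theta\ell(\alpha_0-\eps)}
  \lesssim e^{\ell P(\theta)+2\eps\ell}=\delta^{-\gamma}e^{2\eps\ell}.
\]
Fix one of them. By (R2), each $z_i$ is at distance at least $m_1^{-\ell''-1}$
from both endpoints of the $m_i$-adic interval of its first digit. Since the
first digits of the two pairs differ, $\max_i|z_i-z_i'|\ge m_1^{-\ell''-1}$.
By \eqref{eq:eps}, this is much larger than $\delta$. Thus \eqref{eq:collide}
forces $|z_1-z_1'|\gtrsim m_1^{-\eps\ell}$, and it confines $\{\theta k\}$ to an
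interval of length $\lesssim\delta m_1^{\eps\ell}$.

By \eqref{eq:rotation}, the number of $k$ at which $(J,v)$ collides is
$\lesssim2^j\delta^{1-\gamma}e^{2\eps\ell}m_1^{\eps\ell}$. The lemma follows
from \eqref{eq:eps}.
\end{proof}

The pair of $x$ at step $k$ is
\[
  J=x|_{\lfloor\theta k\rfloor}^{\lfloor\theta k\rfloor+\ell'},\qquad
  v=\tau_2(x|_k^{k+\ell}).
\]
Step $k$ is \emph{clean} if this pair is regular and does not collide at $k$.
The finitely many steps with small $j$ are declared not clean.

\begin{lemma}\label{lem:clean}
There is $c_1\in(0,1/2)$, independent of $\beta$ and $w$, with the following
property. Almost surely, for all large $k$, at most $k^{1-2c_1}$ of the steps
before $k$ are not clean.
\end{lemma}

\begin{proof}
We estimate the expected number of steps in $[2^j,2^{j+1})$ that are not clean.
Call $k$ \emph{interior} if the positions of $J$ and the positions of $v$ lie in
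two different intervals of the form $(b_{r-1}+p,b_r]$. All but $O(j2^{j/2})$
steps in the range are interior.

For interior $k$, the pair $(J,v)$ equals one of $(p+1)^2$ pairs read off at
deterministic positions of two independent blocks. By a union bound it suffices
to treat one such pair. Let $q',q''\in\{\theta,q\}$ be the parameters of the
blocks containing $J$ and $v$.

\emph{Failure of} (R1). By \eqref{eq:gibbs} and the choice of $\zeta$,
\[
  \nu_{q'}\{y:Z(y|n)>e^{n(\alpha_0+\eps)}\}
  \lesssim e^{n(P(q'+\zeta)-P(q')-\zeta(\alpha_0+\eps))}
  \le e^{-n\zeta\eps/2}.
\]
Using the exponent $q''-\zeta$ instead, we get the same bound for the
$\nu_{q''}$-probability that $Z(y|n)<e^{n(\alpha_0-\eps)}$.

\emph{Failure of} (R2). By Lemma~\ref{lem:subword}, a given stretch of $n$ first
coordinates is constant with probability
$\lesssim e^{-nP(q')}S_n(0)\lesssim e^{-n(P(q')-P(0))}$. Since $Z\le S_n(1)$ on
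$\cL_n(Y)$, a given stretch of $n$ second coordinates is constant with
probability $\lesssim e^{-n(P(q'')-q''P(1))}$. By Lemma~\ref{lem:pressure}, both
rates are bounded away from zero for parameters in $[\theta,\theta+\zeta]$.

Hence the pair fails to be regular with probability $\lesssim\delta^{c_0}$,
where $c_0>0$ does not depend on $\beta$ or $w$.

\emph{Collisions.} Let $\mathcal B^{k,v}$ be the set of $J$ such that $(J,v)$ is
regular and collides at $k$. By independence and Lemma~\ref{lem:subword}, the
probability of a collision at an interior step $k$ is
\[
  \lesssim\sum_{q',q''\in\{\theta,q\}}\ \sum_v\nu_{q''}[v]\,
  e^{-\ell'P(q')}\sum_V(\#\mathcal B^{k,v}_V)^{q'}.
\]
By Lemma~\ref{lem:collide}, the average of $\#\mathcal B^{k,v}_V$ over
$k\in[2^j,2^{j+1})$ is $\lesssim Z(V)\delta^{(1-\gamma)/2}$. Jensen's inequality
and \eqref{eq:gibbs} show that the average of the displayed expression is
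$\lesssim\delta^{\theta(1-\gamma)/2}$.

Since $\delta\asymp2^{-j/A}$, the expected number of steps in the range that are
not clean is $\lesssim2^{j(1-4c_1)}$, for some $c_1\in(0,1/8)$ independent of
$\beta$ and $w$. By Markov's inequality and the Borel--Cantelli lemma, almost
surely their number is at most $2^{j(1-3c_1)}$ for all large $j$. Summing over
$j$ proves the lemma.
\end{proof}

\subsection{Completion of the proof}

Set
\[
  \beta_0=\max\Bigl\{\frac34,\ 1-c_1,\ \frac{\log(\theta+\zeta)}{\log\theta}
  \Bigr\}<1,
\]
and let $\beta\in(\beta_0,1)$. Choose $k_1$ so that the following event
$\Omega_0$ has positive probability: the almost sure conclusions of
Lemmas~\ref{lem:gain} and~\ref{lem:clean} hold for all $k\ge k_1$. Define a
nonzero measure on $\pi_wK$ by
\[
  \lambda(B)=\PP(\Omega_0\cap\{\pi_wRx\in B\}).
\]

Let $k$ be large and let $B$ be an interval of length $m_2^{-k}$. Consider a
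step $i$ whose parameter $\ell$ satisfies $i+\ell\le k$. This excludes only the
last $O(\log k)$ steps before $k$. Suppose that step $i$ is clean for two points
$x,x'\in X$ which lie in the same level-$i$ cube and both project into $B$. We
claim that they lie in the same level-$(i+1)$ cube.

Their pairs at step $i$ are regular and have the same word $V$. Moreover,
\[
  m_2^i(\pi_wRx-\pi_wRx')
  =w_1m_1^{\{\theta i\}}(z_1-z_1'+e_1)+w_2(z_2-z_2'+e_2),
  \qquad|e_1|,|e_2|\le\delta.
\]
The left side has absolute value at most $\delta$, so \eqref{eq:collide} holds
at step $i$. Since there is no collision, $(u_1,v_1)=(u_1',v_1')$. This proves
the claim.

We now count the level-$k$ cubes of the points $x$ that arise from $\Omega_0$
and project into $B$. There are at most $(k+1)^{k^{1-2c_1}}$ choices for the set
of steps that are not clean. At each of those steps, and at each of the last
$O(\log k)$ steps, there are at most $m_1m_2$ choices for the next cube. At
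every other step there is at most one. For large $k$, the number of cubes is
therefore at most $\exp(k^{1-c_1})$. Applying \eqref{eq:cube} to each of them
gives
\[
  \lambda(B)\le
  \exp\bigl(k^{1-c_1}+\sqrt{2k}\log C_1-kP(\theta)-c_2k^\beta\bigr).
\]
We have $P(\theta)=\gamma\log m_2$ and $\beta>\max\{1-c_1,1/2\}$. Hence
$\lambda(B)\le m_2^{-\gamma k}\exp(-c_2k^\beta/2)$ for all large $k$. This
proves Proposition~\ref{prop:mass}.\qed

\end{document}
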